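\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\gain}{\mathsf{gain}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\reg}{\mathsf{reg}}
\newcommand{\rank}{\mathsf{rank}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{An Almost Optimal Time--Space Tradeoff for\\ Longest Increasing Subsequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast a longest increasing subsequence of $n$ read-only integers can be found with a given amount of working space.
For every $1\le s\le n$, we give a deterministic algorithm that runs in $n^{2+o(1)}/s$ time with $s\cdot n^{o(1)}$ bits.
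In particular, almost quadratic time and subpolynomial space can be achieved simultaneously.
The algorithm accesses its input sequentially, and in this model it matches, up to the factor $n^{o(1)}$, the lower bound of Kiyomi, Ono, Otachi, Schweitzer, and Tarui, whose own algorithms require $s\ge\sqrt n$.
\end{abstract}

\section{Introduction}

A longest increasing subsequence (LIS) of $n$ integers can be found in $O(n\log n)$ time by \textsc{Patience Sorting}, which may have to store $n$ numbers~\cite{AD}.
Kiyomi, Ono, Otachi, Schweitzer, and Tarui~\cite{KOOST} asked how much time is needed when less memory is available.
For $\sqrt n\le s\le n$, they computed the length of an LIS in $O(\frac1s n^2\log n)$ time with $O(s\log n)$ bits.
They also proved that a sequential access algorithm with $S$ bits needs $\Omega(n^2/S)$ time.

The lower bound holds for every $S$.
The algorithm stops at $\sqrt n$ because it stores an entire pile, and they asked whether polynomial time is possible below this threshold.
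Matsumoto and Kiyomi~\cite{MK} recently answered the question with an algorithm that takes $O(n^{2+\varepsilon})$ time and $O(\sqrt n/2^{\delta\sqrt{\log n}})$ bits, where $\delta>0$ depends on $\varepsilon$.
This does not lower the exponent $1/2$ of the space, and the running time exceeds the lower bound by a factor of more than $\sqrt n$.

\subparagraph{Our results}

We show that the tradeoff $n^2/S$ continues all the way down to subpolynomial space.
Throughout, $O^*(f)$ stands for $f\cdot 2^{O(\log^{7/8}n)}$, which is $f\cdot n^{o(1)}$.

\begin{theorem}\label{thm:main}
Given an integer $s$ with $1\le s\le n$ and a sequence of $n$ integers, a deterministic sequential access algorithm can output a longest increasing subsequence in $O^*(n^2/s)$ time using $O^*(s)$ bits of working space.
\end{theorem}

Together with the lower bound of~\cite{KOOST}, this shows that the best running time of a sequential access algorithm with $S$ bits is $n^{2\pm o(1)}/S$ for every $S$ between $2^{O(\log^{7/8}n)}$ and $n$ (Corollary~\ref{cor:tight}).

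We regard increasing subsequences as monotone paths in a grid.
The algorithm cuts the input into about $K$ windows, runs a dynamic program across them, and obtains the distances inside each window recursively.
It works from coarse to fine precision and uses each approximation to narrow the region examined next.
The main point is to arrange the recursive calls so that their near-optimal paths stay apart.
The loss per level of recursion is then only slightly more than $K$, while the windows shrink by the factor $K$.
As a result, the calls on any window, at any depth, have total size $O^*(n)$ (Section~\ref{sec:size}).
The tables of the dynamic program do not fit in memory and must be recomputed.
We show that this is affordable if the most expensive answers are remembered (Section~\ref{sec:length}).

\subparagraph{Related work}

Savitch's theorem~\cite{Savitch} gives $O(\log^2n)$ bits and quasipolynomial time for LIS.
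Cheng, Jin, Li, and Zheng~\cite{CJLZ} used recursion on blocks to \emph{approximate} LIS and other string measures in polynomial time and small space.
The exact algorithm of~\cite{MK} builds on one for longest common subsequence by Kiyomi, Horiyama, and Otachi~\cite{KHO}.

Several of our tools are classical.
Uncrossing of paths and the Monge inequality have long been used for alignment grids~\cite{AALM,Maes}.
So has divide and conquer on monotone maximizers~\cite{SMAWK}.
Solving a path problem at increasing precision is the idea of scaling~\cite{Gabow}.
Our base case uses Tiskin's semi-local string comparison~\cite{Tiskin}, and we recover a subsequence from midpoints as Hirschberg~\cite{Hirschberg} does.

\section{Preliminaries}

The input $\tau(1),\dots,\tau(n)$ consists of $O(\log n)$-bit integers in read-only memory, and the output is write-only.
The working memory allows random access and is measured in bits.
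\emph{Sequential access} means that reading $\tau(i)$ right after $\tau(j)$ takes $|i-j|$ additional steps.
Replacing $\tau(i)$ by $n\tau(i)-i$ plus an offset preserves the increasing subsequences.
We thus assume that the entries are distinct and lie in $\{1,\dots,U\}$, where $n\le U\le n^{O(1)}$.
We also assume that $s$ is a power of two.
Put
\[
K=2^{\lceil\log^{5/8}n\rceil},\quad B=2^{\lceil\log^{7/8}n\rceil},\quad D=\lceil\log U\rceil+1,\quad g=\lceil\sqrt D\rceil,\quad \Gamma=32^{g+2}.
\]

We pad the input with blanks to the least length of the form $N=sK^b$.
Then $N<Kn$ and $b=O(\log^{3/8}n)$.
We will use that $\log n\le\Gamma^{O(1)}$, $\Gamma\le K^{O(1)}$, and $\Gamma^{O(b)}=O^*(1)$.

The integers $0,\dots,N$ are called \emph{times}, and $\tau(t)$ sits between the times $t-1$ and $t$.
For $0\le h\le b$, the \emph{windows of depth $h$} divide $[0,N]$ into $K^h$ intervals of equal length.
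The length of a window $J$ is $|J|$.
Windows of depth $b$ are \emph{blocks}, and multiples of $s$ are \emph{boundaries}.

The next fact follows from the semi-local comparison of a sequence with its sorted version, combined with a range tree.

\begin{proposition}[{\cite[Section 8.1]{Tiskin}}]\label{prop:tiskin}
A sequence of at most $s$ distinct integers can be preprocessed in $s\polylog n$ time and space so that, given $x\le z$, the length of an LIS among the entries in $(x,z]$ can be returned in $\polylog n$ time.
\end{proposition}

\section{Paths and hulls}

A \emph{vertex} is a pair of a time and a \emph{position} in $\{0,\dots,U\}$.
A \emph{query} $q=(u\to v)$ consists of vertices $u=(a,x)$ and $v=(c,z)$ with $a<c$ and $x\le z$.
Its \emph{span} is $[a,c]$, and its \emph{box} consists of the entries $\tau(t)\in(x,z]$ with $a<t\le c$.

A \emph{path} of $q$ is a non-decreasing integer function $\gamma$ on $\{a,\dots,c\}$ with $\gamma(a)=x$ and $\gamma(c)=z$.
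It \emph{collects} $\tau(t)$ if $\gamma(t-1)<\tau(t)\le\gamma(t)$, and $\gain(\gamma)$ is the number of entries it collects.
The collected entries increase, and every increasing subsequence of the box is collected by some path.
Hence the maximum gain $d(q)$ is the length of an LIS of the box.
The \emph{loss} of $\gamma$ is $d(q)-\gain(\gamma)$, and the loss of a vertex is the least loss of a path through it.
All these notions are preserved by the \emph{mirror image}, which reverses both times and positions.

For queries with the same span, $q\le q'$ means that both end positions of $q$ are at most those of $q'$.
When the span is understood, we write a query as $y\to z$, giving only the positions.
Pointwise minimum and maximum are denoted by $\wedge$ and $\vee$.

\begin{observation}\label{obs:uncross}
If $\gamma,\gamma'$ have the same span, then $\gain(\gamma\wedge\gamma')+\gain(\gamma\vee\gamma')=\gain(\gamma)+\gain(\gamma')$.
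In particular, if they are paths of $q\le q'$, then $\gamma\wedge\gamma'$ and $\gamma\vee\gamma'$ are paths of $q$ and $q'$ with the same total loss.
Moreover, for $y\le y'\le z\le z'$,
\begin{equation}\label{eq:monge}
\mu(y,y';z,z'):=d(y\to z)+d(y'\to z')-d(y\to z')-d(y'\to z)\ \ge\ 0 .
\end{equation}
\end{observation}
\begin{proof}
The gain is $\sum_t([\tau(t)\le\gamma(t)]-[\tau(t)\le\gamma(t-1)])$, and each bracket depends on a single value of $\gamma$.
This gives the identity.
For~\eqref{eq:monge}, apply it to optimal paths of $y\to z'$ and $y'\to z$.
\end{proof}

The \emph{hull} $H_\eta(q,t)$ is the smallest interval containing $\gamma(t)$ for all paths $\gamma$ of $q$ with loss at most $\eta$.
We say that $q$ and $q'$ are \emph{$\eta$-apart at $t$} if $H_\eta(q,t)$ lies strictly below $H_\eta(q',t)$.

\begin{lemma}\label{lem:hull}
\begin{enumerate}
\item[(a)] If $q\le q'$, then each end of $H_\eta(q,t)$ is at most the corresponding end of $H_\eta(q',t)$.
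\item[(b)] If both vertices of $q'$ lie in the $\eta$-hulls of $q$ at their times, then $H_{\eta'}(q',t)\subseteq H_{2\eta+\eta'}(q,t)$ throughout the span of $q'$.
\item[(c)] If $q_0\le\dots\le q_{2j}$, where $j\ge1$, and consecutive queries are $\delta$-apart at $t$, then $q_0$ and $q_{2j}$ are $j\delta$-apart at $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply Observation~\ref{obs:uncross} to a path attaining an end of one hull and an optimal path of the other query.

(b) The maximum of two paths of $q$ with loss at most $\eta$ has loss at most $2\eta$.
So some path $\beta$ of $q$ with loss at most $2\eta$ passes weakly above both vertices of $q'$.
Let $\gamma$ be a path of $q'$ with loss at most $\eta'$.
On the span of $q'$, the minimum $\beta\wedge\gamma$ is a path of $q'$, so its gain is at most $\gain(\gamma)+\eta'$.
Replacing $\beta$ by $\beta\vee\gamma$ on this span therefore costs at most $\eta'$.
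This bounds $\gamma(t)$ from above, and the lower bound is symmetric.

(c) Let $\ell_i(p)$ be the loss of $(t,p)$ for $q_i$, or $\infty$ if no path of $q_i$ passes there.
Choose $p_i$ with $\ell_i(p_i)=0$; then $p_0<\dots<p_{2j}$.
For $p\le p_i$, uncross a best path of $q_{i+1}$ through $p$ with an optimal path of $q_i$ through $p_i$.
This gives $\ell_{i+1}(p)\ge\ell_i(p)+\ell_{i+1}(p_i)\ge\ell_i(p)+\delta$, where the last step is strict unless $\ell_i(p)=\infty$.
Thus $\ell_{2j}(p)>j\delta$ for all $p\le p_j$.
Symmetrically, $\ell_0(p)>j\delta$ for all $p\ge p_j$.
\end{proof}

\section{A recursion for the length}\label{sec:rec}

In this section and the next, memory is unlimited.

\subsection{Requests}

A \emph{request} of a window $J$ consists of a query $q=((a,x)\to(c,z))$ with boundaries $a,c\in J$, a \emph{tolerance} $\varepsilon\ge1/4$ that is a power of two, and a boundary $t$ with $a<t<c$.
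An \emph{answer} consists of
\begin{itemize}
\item an integer in $[d(q)-\varepsilon,\,d(q)]$, and
\item an interval containing $H_\varepsilon(q,t)$ whose two ends have loss at most $2\varepsilon$ at time $t$.
\end{itemize}
If $c=a+s$, then $t$ and the interval are omitted.
When only the value is needed, we take $t=a+s$.
Losses are integers, so an answer for tolerance $1/4$ is exact and is valid for every tolerance.
Smaller tolerances are therefore always rounded up to $1/4$.

Let $P$ be the number of entries in the box.
The request is \emph{trivial} if $c=a+s$ or $P\le\varepsilon$.
In the first case we use Proposition~\ref{prop:tiskin}, and in the second we answer $0$ and $[x,z]$.

For a nontrivial request, we take the blocks $[a,a+s]$ and $[c-s,c]$ and partition $[a+s,t]$ and $[t,c-s]$ into maximal windows.
This yields \emph{checkpoints} $a=t_0<\dots<t_k=c$ that include $t$, with $k\le4Kb+2$.
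Each $[t_{i-1},t_i]$ is a window strictly inside $J$.
Let $\Lambda$ be the least power of two that is at least $4(4Kb+2)(2D+6)\Gamma$.
Note that $\Lambda\le K\Gamma^{O(1)}$.

We keep an interval $I_i$ of positions for each checkpoint.
Always $I_0=\{x\}$ and $I_k=\{z\}$, and the other intervals are initially $[x,z]$.
We run one \emph{stage} for each power of two $\eta$ with $\varepsilon\le\eta<P$, in decreasing order.
At the start of stage $\eta$ we have
\begin{equation}\label{eq:inv}
H_{2\eta}(q,t_i)\subseteq I_i\subseteq H_{4\eta}(q,t_i)\qquad\text{for all }i.
\end{equation}
For the first stage this holds because $P\le2\eta$.
The stage proceeds as follows.
\begin{enumerate}
\item Replace the lower ends of the $I_i$ by their prefix maxima and the upper ends by their suffix minima.
Since paths are non-decreasing, this preserves~\eqref{eq:inv}.
\item For $p\in I_i$, let $F_i(p)$ be the largest gain of a path from $(a,x)$ to $(t_i,p)$ that visits $I_j$ at each checkpoint $t_j\le t_i$.
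For $0<i<k$, compute a function $f_i$ with
\begin{equation}\label{eq:approx}
F_i-\eta/4\le f_i\le F_i .
\end{equation}
In the mirror image, compute the corresponding function $\bar f_i$ for paths from $(t_i,p)$ to $(c,z)$.
\item For $0<i<k$, let $M_i=\max(f_i+\bar f_i)$.
Replace $I_i$ by the smallest interval that contains all $p\in I_i$ with $f_i(p)+\bar f_i(p)\ge M_i-3\eta/2$.
\end{enumerate}

Every path of loss at most $\eta$ visits all the old intervals.
Hence $d(q)-\eta/2\le M_i\le d(q)$, and every position of loss at most $\eta$ is selected in Step~3.
Conversely, every selected position has loss at most $2\eta$.
So~\eqref{eq:inv} holds for the next stage.
After the last stage, $M_i$ and $I_i$ for $t_i=t$ form an answer.

It remains to carry out Step~2.
We describe how to obtain $f_i$ from $f_{i-1}$ using requests of the window $[a',c']=[t_{i-1},t_i]$, called \emph{subrequests}.
Put $\delta=\eta/\Lambda$.
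A query $y\to z$ now has span $[a',c']$.

\subsection{Fans}

We need $d(y\to z)$ for one $y$ and many $z$.
The optimal paths may share a long initial part, which we cannot afford to examine for each $z$.

An \emph{outward fan} from $y$ over an interval of positions at least $y$ is built on the binary subdivision of that interval.
A node $[z,z']$ with $z'-z\ge2$ has the midpoint $m=\lfloor(z+z')/2\rfloor$ and the children $[z,m]$ and $[m,z']$.
Such a node has depth less than $D$.
It inherits from its parent a vertex $h$, its \emph{hub}, and an integer $\val(h)$.
The root starts with the hub $(a',y)$ and the value $0$.

If the depth of the node is $jg$ for an integer $j$, we first \emph{advance} the hub.
Put $e_j=32^j\delta$ and $\theta=4e_j$.
For a boundary $t$ strictly between the time of $h$ and $c'$, consider the intervals answered at $t$, with tolerance $\theta$, for $h\to(c',z)$ and $h\to(c',z')$.
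Call $t$ \emph{good} if the upper end $p$ of the first is at least the lower end of the second.
By convention the time of $h$ is good and $c'$ is not.
Binary search finds a good boundary $t^*$ such that $t^*+s$ is not good.
If $t^*$ is later than $h$, the new hub is $h'=(t^*,p)$, and $\val(h')$ is $\val(h)$ plus the answer for $h\to h'$ with tolerance $\delta$.
Otherwise the hub is unchanged.

With the resulting hub $h$, the \emph{estimate} of $d(y\to m)$ is $\val(h)$ plus the answer for $h\to(c',m)$ with tolerance $\delta$.
The two ends of the root are estimated, if needed, by direct subrequests with tolerance $\delta$.
Only nodes on the way to a needed estimate are computed.
An \emph{inward fan} to $z$ over an interval of positions at most $z$ is the mirror image of this construction.

\begin{lemma}\label{lem:fan}
An outward fan from $y$ has the following properties.
\begin{enumerate}
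\item[(a)] The estimate of $d(y\to m)$ lies in $[d(y\to m)-\Gamma\delta,\,d(y\to m)]$.
\item[(b)] For each subrequest issued at a node $[z,z']$, there is $w\in[z,z']$ such that some path of $y\to w$ with loss at most $\Gamma\delta$ passes through both vertices of the subrequest.
\item[(c)] If advancing at $[z,z']$ ends with $t^*$, then $y\to z$ and $y\to z'$ are $\delta$-apart at every time in $[t^*+s,c']$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly $\val(h)$ never exceeds the largest gain from $(a',y)$ to $h$.
We claim that before advancing at depth $jg$,
\[
\val(h)+d(h\to(c',w))\ge d(y\to w)-e_j\qquad\text{for all }w\in[z,z'],
\]
and that afterwards the same holds with $e_{j+1}$.
This is clear at the root before advancing.

Suppose the hub moves to $h'=(t^*,p)$.
There is a path $\alpha$ of $h\to(c',z)$ through $h'$ with loss at most $2\theta$.
There is also a path of $h\to(c',z')$ with loss at most $2\theta$ that passes weakly below $h'$.
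Its maximum $\beta$ with $\alpha$ passes through $h'$ and has loss at most $4\theta$.
If $\gamma$ is an optimal path of $h\to(c',w)$, then $(\gamma\vee\alpha)\wedge\beta$ is a path of the same query through $h'$ with loss at most $6\theta$.
Since $e_j+6\theta+\delta\le e_{j+1}$, the claim follows.
As $j\le g$, it implies (a) and (b); for the subrequest $h\to h'$ take $w=z$.

For (c), we may assume $t^*+s<c'$.
Let $h$ be the hub before advancing.
Then $h\to(c',z)$ and $h\to(c',z')$ are $\theta$-apart at $t^*+s$.
Suppose that paths $\alpha$ of $y\to z$ and $\beta$ of $y\to z'$ have loss at most $\delta$ and satisfy $\alpha(t)\ge\beta(t)$ for some $t\ge t^*+s$.
Replace $\beta$ by $\alpha\vee\beta$, so that the two paths meet at time $t$.
Then give both the same optimal initial part up to time $t$.
Now they agree at $t^*+s$ and have loss at most $2\delta$ each.

By the claim and uncrossing, the two queries also have paths $\alpha'\le\beta'$ through $h$ with total loss at most $2e_j$.
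The paths $(\alpha\vee\alpha')\wedge\beta'$ and $(\beta\wedge\beta')\vee\alpha'$ are $\alpha$ and $\beta$ clamped between $\alpha'$ and $\beta'$.
They pass through $h$, agree at $t^*+s$, and have loss at most $2\delta+2e_j\le\theta$ each.
Their parts after $h$ contradict $\theta$-apartness.
\end{proof}

Advancing only at every $g$th level keeps the error $e_j$ subpolynomial, while each hub is used by only $O(2^g\log n)$ subrequests.

\subsection{Crossing a window}

We compute $f_i$ at some positions of $I_i$, called \emph{items}, which include both ends of $I_i$.
Elsewhere $f_i$ takes its value at the preceding item.
Each item $z$ has a \emph{source} $y\le z$, which is an item of the previous checkpoint.
Both values and sources will be non-decreasing in $z$.
Checkpoint $0$ has one item, with value $0$.

To \emph{evaluate $z$ over $[y,y']$}, we use the inward fan to $z$ over $[y,\min\{y',z\}]$.
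The source of $z$ is the first item $w$ in this range that maximizes $f_{i-1}(w)$ plus the estimate of $d(w\to z)$, and the maximum is the value of $z$.

There are two \emph{initial evaluations}.
We evaluate the lower end of $I_i$ over $I_{i-1}$, and then the upper end over the part of $I_{i-1}$ that starts at the source just found.
If necessary, the second value is raised to the first.

We then grow a tree $T_i$ by binary subdivision from the root $I_i$.
Let $[z,z']$ be a node whose ends have the sources $y$ and $y'$.
It is a leaf if $z'-z\le1$ or $f_i(z')-f_i(z)\le\delta$.
Otherwise its midpoint $m$ becomes an item as follows.
\begin{itemize}
\item If no ancestor is narrow, the node is \emph{tested}.
It is \emph{wide} if $y'>z$, or if the estimate of $\mu(y,y';z,z')$ obtained from four subrequests with tolerance $\delta$ exceeds $5\delta$.
Otherwise it is \emph{narrow}.
\item At a wide node, we evaluate $m$ over $[y,y']$.
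\item A narrow node starts an outward fan from $y$ over $[z,z']$.
This fan serves the node and all its descendants.
Each of their midpoints $m$ gets the source $y$, and its value is $f_{i-1}(y)$ plus the estimate of $d(y\to m)$.
\end{itemize}
In all cases, the new value is then clamped between the values at the two ends of its node.

The estimate of $\mu$ is off by at most $2\delta$.
So a narrow node has $\mu\le7\delta$, and a wide node has $y'>z$ or $\mu>3\delta$.
In particular, $y<y'$ at a wide node.

\begin{observation}\label{obs:wide}
At a wide node, $y\to z$ and $y'\to z'$ are $\delta$-apart at all times.
\end{observation}
\begin{proof}
This is clear if $y'>z$.
Otherwise suppose that paths $\alpha,\beta$ of the two queries with loss at most $\delta$ satisfy $\alpha(t)\ge\beta(t)$.
Then $\alpha$ and $\alpha\vee\beta$ meet at time $t$ and have total loss at most $3\delta$.
Exchanging their final parts shows that $\mu\le3\delta$.
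\end{proof}

\begin{lemma}
The functions $f_i$ satisfy~\eqref{eq:approx}.
\end{lemma}
\begin{proof}
For items $w\le p$ of checkpoint $i-1$, put $V(w,p)=f_{i-1}(w)+d(w\to p)$, and let $\varphi(p)=\max_wV(w,p)$.
The distance $d(w\to p)$ is non-increasing in $w$ and non-decreasing in $p$.
Hence $\varphi$ is non-decreasing, and $F_{i-1}-e\le f_{i-1}\le F_{i-1}$ implies $F_i-e\le\varphi\le F_i$.
By the choice of $\Lambda$, it suffices to show that $\varphi-(2D+6)\Gamma\delta\le f_i\le\varphi$.

For an item $z$ with source $y$, let $\reg(z)=\varphi(z)-V(y,z)$.
Consider a node $[z,z']$ with sources $y,y'$, and let $p\in[z,z']$.
By~\eqref{eq:monge},
\[
V(w,p)\le V(y,p)+\reg(z)\ \text{ if }w<y,\qquad
V(w,p)\le V(y',p)+\reg(z')\ \text{ if }y'<w\le p .
\]
Restricting the source of $p$ to $[y,y']$ thus costs at most $\max\{\reg(z),\reg(z')\}$, and the fan costs another $\Gamma\delta$.
The same argument applies to the initial evaluations.
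By induction on the depth, all evaluated items have $\reg\le(D+2)\Gamma\delta$.

At a narrow node, $\mu(y,w;z,p)\le\mu(y,y';z,z')\le7\delta$ for $w\in[y,y']$, by~\eqref{eq:monge}.
Hence $V(w,p)\le V(y,p)+\reg(z)+7\delta$.
So the items below it have $\reg\le2(D+2)\Gamma\delta+7\delta$.

The value assigned to an item adds an error of at most $\Gamma\delta$.
Clamping preserves both bounds because $\varphi$ is non-decreasing.
Extending $f_i$ across a leaf adds at most $\delta$.
\end{proof}

This completes the description of the recursion, and every request is answered correctly by induction on the depth of its window.

The \emph{size} $\sigma(r)$ of a request $r$ is the sum of $1+\Delta/\delta$ over all trees $T_i$ of all its stages, in both directions, where $\Delta$ is the difference of the values at the two ends of $I_i$.
Trivial requests have size $0$.
A tree has at most $\Delta/\delta$ inner nodes at each depth.
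The source ranges of its wide nodes of equal depth overlap only in their ends.
Therefore $r$ has at most $\sigma(r)\polylog n$ subrequests.

\section{The size of the recursion}\label{sec:size}

Start with a request of $[0,N]$ that has span $[0,N]$ and tolerance $1/4$, and consider the tree of all requests it generates.
Equal requests issued at different places are counted separately.
We prove the following.

\begin{theorem}\label{thm:size}
For every window $J$, the requests of $J$ in this tree have total size $O^*(n)$.
\end{theorem}

\subsection{Tracks}

A request with span $[a,c]$ is \emph{active} at the times in $[a+s,c-s]$.
A \emph{track} of precision $\delta$ on $J$ is a sequence of requests of $J$ with tolerance at least $\delta$.
Each of them has a \emph{shadow}, which is a query with span $J$, and the following conditions hold.
\begin{enumerate}
\item[(T1)] The shadows are non-decreasing along the sequence.
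\item[(T2)] For each request, some path of its shadow with loss at most $\Gamma\delta$ passes through both vertices of the request.
\item[(T3)] If three requests are active at $t$, then the shadows of the first and the third are $\delta$-apart at $t$.
\end{enumerate}

\begin{lemma}\label{lem:spread}
Let $\eta\ge\delta$ and $\kappa(\eta)=4(\lceil\eta/\delta\rceil+\Gamma)=O(\Gamma\eta/\delta)$.
List the requests of a track that are active at $t$.
If the places of two requests in this list differ by at least $\kappa(\eta)$, then their $\eta$-hulls at $t$ are disjoint and appear in the order of the list.
\end{lemma}
\begin{proof}
By (T2), the $\eta$-hull of a request lies in the $(\eta+\Gamma\delta)$-hull of its shadow.
Apply Lemma~\ref{lem:hull}(c) to every second shadow in the list, and use Lemma~\ref{lem:hull}(a).
\end{proof}

\begin{lemma}\label{lem:one}
The subrequests issued for one tree $T_i$ in stage $\eta$ can be partitioned into $\Gamma^{O(1)}$ tracks of precision $\delta'=\max\{\eta/\Lambda,1/4\}$.
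Their shadows start in $I_{i-1}$ and end in $I_i$.
\end{lemma}
\begin{proof}
A subrequest that spans the window is its own shadow.
The other subrequests get their shadows from Lemma~\ref{lem:fan}(b) or its mirror image.
This gives (T2).

A \emph{witness} for a subrequest is a pair of queries $q^-\le q^+$ that enclose its shadow and are $\delta'$-apart whenever the subrequest is active.
Being $(\eta/\Lambda)$-apart is the same as being $\delta'$-apart, since losses are integers.
We use two kinds of witnesses.
\begin{itemize}
\item A wide node supplies $y\to z$ and $y'\to z'$, by Observation~\ref{obs:wide}.
This pair serves the tests at its children, the direct subrequests and the first advance of its inward fan, and the first advance of the outward fan of a narrow child.
\item A fan node at which the hub is advanced supplies the queries for its two ends, by Lemma~\ref{lem:fan}(c).
This pair serves the estimates in that node's subtree until the next advance, as well as the next advances themselves.
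All these subrequests start at the hub, or end there in an inward fan.
\end{itemize}
Only $O(\log n)$ subrequests, belonging to the root of $T_i$ or the initial evaluations, have no witness.
Each of them forms a track of its own.

Each witness serves $O(2^g\log n)$ subrequests, which we number.
Label a subrequest by this number and by the following data on the node that supplies its witness: its kind (wide, inward fan, or outward fan), its depth in its fan if it has one, and the depth of the corresponding wide or narrow node of $T_i$.
The two initial evaluations get labels of their own.
There are $\Gamma^{O(1)}$ labels.

Nodes of equal depth overlap only in their ends, and sources are monotone.
Hence the witnesses of the subrequests with one label can be ordered so that each $q^+$ is at most the next $q^-$.
This gives (T1).
Among three active subrequests, the witness of the second lies between the shadows of the first and the third.
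So (T3) follows from Lemma~\ref{lem:hull}(a).
\end{proof}

The \emph{weight} of a track of precision $\delta$ is $1/\delta$.

\begin{lemma}\label{lem:weight}
The requests of a window of depth $h<b$ can be partitioned into tracks of total weight at most $4(K\Gamma^{O(1)})^h$.
\end{lemma}
\begin{proof}
The initial request is a track of weight $4$.
Let $J'$ be a window that is not a block, and consider a track of precision $\delta_0$ on a window $J\supsetneq J'$.
Fix a direction and a power of two $\eta\ge\delta_0$.
List the requests of the track that have a stage $\eta$ and use $J'$ as one of their windows.
All of them are active throughout $J'$.
Divide them into classes by their place in this list modulo $\kappa(9\eta)$.
By Lemma~\ref{lem:spread}, the requests of one class have disjoint and increasing $9\eta$-hulls at every time of $J'$.

Apply Lemma~\ref{lem:one} to each request of a class, and concatenate their $j$th tracks for each $j$.
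We claim that the results are tracks.
By~\eqref{eq:inv}, the shadow of a subrequest starts and ends in the $4\eta$-hulls of its parent.
This gives (T1).
By Lemma~\ref{lem:hull}(b) and $\delta'\le\eta$, the $\delta'$-hulls of the shadow lie in the $9\eta$-hulls of the parent.
So shadows with different parents are $\delta'$-apart throughout $J'$, which gives (T3).

We obtain $\Gamma^{O(1)}\eta/\delta_0$ tracks, each of weight at most $\Lambda/\eta$.
There are $O(\log n)$ values of $\eta$.
Hence a track of weight $1/\delta_0$ produces total weight at most $K\Gamma^{O(1)}/\delta_0$ on $J'$.
Writing $\Phi$ for the total weight on a window, we get $\Phi(J')\le K\Gamma^{O(1)}\sum_{J\supsetneq J'}\Phi(J)$.
The lemma follows by induction on the depth.
\end{proof}

\subsection{The size of a track}

Consider stage $\eta$ of a request with query $q$ and span $[a,c]$.
An entry is \emph{inside} an interval $[p,p']$ if it lies in $(p,p']$.
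The \emph{zone} $Z$ of the stage consists of the entries $\tau(t)$, $a<t\le c$, that are inside $H_{8\eta}(q,t')$, where $t'$ is $t-1$ or $t$ clamped to $[a+s,c-s]$.

\begin{lemma}\label{lem:zone}
We have $|Z|\ge\eta$, and every tree of the stage has $\Delta\le|Z|+\eta/4$.
\end{lemma}
\begin{proof}
Note that $8\eta$ is a positive integer.
If $d(q)\le8\eta$, then every path has loss at most $8\eta$, and $Z$ contains all $P>\eta$ entries of the box.
Otherwise an optimal path $\gamma$ collects more than $8\eta$ entries.
A collected entry $\tau(t)$ outside the first and last blocks is in $Z$, because lowering $\gamma(t)$ to $\gamma(t-1)$ loses at most one entry.
If $\tau(t)$ is among the last $8\eta$ entries collected in the first block, it is also in $Z$.
Indeed, replacing $\gamma$ by $\min\{\gamma,\tau(t)-1\}$ up to time $a+s$ loses at most $8\eta$ entries.
The last block is symmetric, and so $|Z|\ge8\eta$.

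For the second claim, consider a forward tree $T_i$.
Let $\gamma$ attain $F_i$ at the upper end of $I_i$.
Let $\gamma'$ pass through the lower ends of $I_0,\dots,I_i$ and be optimal between consecutive checkpoints.
By~\eqref{eq:approx}, $\Delta\le\gain(\gamma)-\gain(\gamma')+\eta/4$.
By~\eqref{eq:inv} and Lemma~\ref{lem:hull}(b), both paths stay in the $8\eta$-hulls of $q$.

In the first block, $\gamma$ gains more than $\gamma'$ by at most the number of entries of that block in $(\gamma'(t_1),\gamma(t_1)]$.
These belong to $Z$.
A later entry $\tau(t)$ collected only by $\gamma$ satisfies $\gamma'(t)<\tau(t)\le\gamma(t)$ or $\gamma(t-1)<\tau(t)\le\gamma'(t-1)$.
It also belongs to $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Requests of blocks are trivial, so let $J$ have depth $h<b$.
By Lemma~\ref{lem:zone}, stage $\eta$ contributes at most $K^{O(1)}|Z|/\eta$ to the size of a request.

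Fix a track of precision $\delta_0$ on $J$.
An entry $\tau(t)$ enters a zone through one of at most four times: $t-1$, $t$, and the two ends of its block.
The request is active at that time.
By Lemma~\ref{lem:spread}, the entry lies in the zones for stage $\eta$ of at most $4\kappa(8\eta)=O(\Gamma\eta/\delta_0)$ requests of the track.
Summing over entries and stages, the track has total size at most $K^{O(1)}|J|/\delta_0$.

By Lemma~\ref{lem:weight}, the total size on $J$ is at most
\[
K^{O(1)}\cdot\frac{N}{K^h}\cdot(K\Gamma^{O(1)})^h=O^*(n).\qedhere
\]
\end{proof}

For a request $r$ of $J$, define $W(r)=|J|\sigma(r)+\sum_{r'}W(r')$, where $r'$ ranges over the subrequests of $r$.
The windows of each depth have total length $N$, so we obtain the following.

\begin{corollary}\label{cor:W}
The initial request has $W=O^*(n^2)$.
\end{corollary}

\section{An algorithm for computing the length}\label{sec:length}

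We now carry out the recursion with $O^*(s)$ bits.
A \emph{round} is a set of at most $s$ subrequests of the same window that are issued together.

\subsection{Recomputing the trees}

\begin{lemma}\label{lem:large}
Apart from answering its subrequests, a nontrivial request $r$ with known $P$ can be processed with $O^*(s)$ bits, in $O^*(s+\sigma(r))$ time and $O^*(1+\sigma(r)/s)$ rounds.
Only the subrequests of Section~\ref{sec:rec} are issued, each at most $R=2^{O(\log^{3/4}n)}$ times.
\end{lemma}
\begin{proof}
Fix a stage and a direction.
The \emph{rank} of an item is its value plus the rank of its source, and the item of checkpoint $0$ has rank $0$.
Ranks are non-decreasing along each checkpoint.

The \emph{record} of a node of $T_i$ has $O(1)$ words.
It holds the depth of the node, the positions, values, and ranks of its ends and their sources, and the state of its outward fan, if any.
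To \emph{expand} a node is to compute the records of its children.
Only a wide node needs more than its own record for this: it reads, in order, the items between its sources.
While reading, we retain the nodes of the inward fan above the most recent item, so no subrequest is repeated within one expansion.
A chunk of $O(Ds)$ items is handled level by level in $\polylog n$ rounds.

The \emph{trace} of an item of checkpoint $i$ consists of
\begin{itemize}
\item the record of the root of $T_i$,
\item the records of the nodes having the item in their interior, and of their children, and
\item the trace of its source.
\end{itemize}
It has $O(kD)$ words.

We describe a procedure $\textsc{List}(\alpha,\beta)$.
It takes two items $\alpha\le\beta$ of a checkpoint $j$, with their traces.
It outputs the items between them, with traces, in chunks, and in either prescribed order.
Let $\alpha_i,\beta_i$ be the iterated sources of $\alpha,\beta$ at checkpoint $i\le j$, and put $w=\rank(\beta)-\rank(\alpha)$.
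Both the ranks and the values of $\alpha_i$ and $\beta_i$ differ by at most $w$.
The call expands only nodes of $T_i$ contained in $[\alpha_i,\beta_i]$.
The maximal such nodes appear in the traces, and all such nodes have their sources in $[\alpha_{i-1},\beta_{i-1}]$.

If $w\le s\delta$, there are $O(Ds)$ such nodes for each $i$.
We compute all of them in memory, for $i=1,\dots,j$ in turn.

Otherwise, \emph{mark} a node $[z,z']\subseteq[\alpha_i,\beta_i]$ if $(\rank(z),\rank(z')]$ contains one of the numbers $\rank(\alpha_i)+lw/B$, $1\le l\le B$.
The \emph{cuts} of checkpoint $i$ are $\alpha_i$, $\beta_i$, and the ends of the marked leaves.
There are at most $2B+2$ cuts.
Two consecutive cuts either bound a leaf or differ in rank by at most $w/B$.
Once the cuts and their traces are known, we can therefore list $[\alpha_i,\beta_i]$ by recursive calls whose parameter is at most $w/B$.

We find the cuts for $i=1,\dots,j$ in turn, by expanding the marked nodes depth by depth.
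There are at most $B$ at each depth, and one listing of $[\alpha_{i-1},\beta_{i-1}]$ serves all of them.
One more listing supplies the traces of the sources of the cuts.
Finally we list $[\alpha_j,\beta_j]$.

The recursion of \textsc{List} has depth $O(\log n/\log B)=O(\log^{1/8}n)$, and each level holds $O^*(s)$ bits.
A call makes $O(kD)$ listings.
Within one listing, the ranges of different recursive calls overlap only in their ends at every checkpoint, so each node is passed to at most one of them.
Hence a node is expanded at most $(kD)^{O(\log^{1/8}n)}=2^{O(\log^{3/4}n)}$ times.

Each call has $O(kDB)$ children, and $w$ drops by the factor $B$ until it reaches $s\delta$.
Thus there are $O^*(1+w/(s\delta))$ calls in total.
Each accounts for $O^*(s)$ time and $O^*(1)$ rounds, including the processing of its output.
Since $w$ is a sum of differences of values, $w\le\delta\sigma(r)$.

To run the stage, we obtain the root of $T_i$ and the traces of its ends from three listings of checkpoint $i-1$, for $i=1,\dots,k-1$ in turn.
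We do the same in the mirror image.
For Step~3, we merge the forward and backward listings of checkpoint $i$ twice, first to find $M_i$ and then to find the new interval.
Altogether there are $O(k)$ outermost calls of \textsc{List} per stage.
\end{proof}

\subsection{The algorithm}

The procedure $\textsc{Batch}(J)$ answers up to $s$ requests of $J$.
Every round of subrequests is answered by one recursive call of \textsc{Batch}.
\begin{enumerate}
\item Scan $J$ once.
Count the entries in all boxes, using a search tree with counters on the at most $2s$ end positions.
Answer the trivial requests, applying Proposition~\ref{prop:tiskin} to one block at a time.
\item For $\lambda=1,2,4,\dots,s$, divide the unanswered requests into \emph{groups} of $s/\lambda$, the last possibly smaller, and process one group at a time.
Run the requests of a group together, with all their trees in memory.
Abandon a request as soon as it needs more than $\lambda$ subrequests.
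\item Process the remaining requests one at a time by Lemma~\ref{lem:large}, using the cache described below.
\end{enumerate}

In Step~2, a group goes through the values of $\eta$ together.
In each stage it visits the windows used by its requests in the order of their right ends, and then does the same in the mirror image.
The trees and fans are grown level by level.
So a group needs $O^*(s)$ bits and makes $\polylog n$ rounds on each window strictly inside $J$.

An \emph{execution} of a request is its processing by one call of \textsc{Batch}.
For a request $r$ of $J$, let $\cost(r)$ be $|J|\sigma(r)$ plus the costs of all executions of subrequests caused by one execution of $r$, including those in abandoned attempts.
The algorithm computes this number and returns it with the answer.

In Step~3, the \emph{cache} of $r$ holds the answers to the $B$ most costly subrequests of $r$ executed so far in this step, with ties broken by a fixed order.
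Cached subrequests are not executed again.
Neither the answer to $r$ nor the subrequests it executes depend on the other requests in its batch, so $\cost(r)$ is well defined.

\subsection{Time and space complexity}

The recomputation in Lemma~\ref{lem:large} could multiply the work by $R$ at every depth.
The cache prevents this.

\begin{lemma}\label{lem:cost}
The initial request has cost $O^*(n^2)$.
\end{lemma}
\begin{proof}
Let $\xi=\log R/\log B=O(\log^{-1/8}n)$ and $L=\log s+2$.
We show by induction that $\cost(r)\le(2L)^hW(r)^{1+\xi}$ for a request $r$ of a window $J$ of depth at least $b-h$.
Trivial requests have cost $0$.

The $B$ most costly subrequests of $r$ never leave the cache once they have entered it.
They are therefore executed at most $L$ times in Steps~2 and~3 together.
Any other subrequest is executed at most $L+R$ times.

The total cost of these other subrequests is at most the total cost of the subrequests outside the $B$ largest in $W$.
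Each of the latter has $W(r')\le W(r)/B$.
By induction,
\begin{align*}
\cost(r)&\le|J|\sigma(r)+L(2L)^{h-1}\sum_{r'}W(r')^{1+\xi}+R\,(2L)^{h-1}\,W(r)\,(W(r)/B)^{\xi}\\
&\le(L+1)(2L)^{h-1}W(r)^{1+\xi},
\end{align*}
because $B^\xi=R$.
This proves the claim.
Now apply Corollary~\ref{cor:W}, noting that $(2L)^b$ and $n^{O(\xi)}$ are $O^*(1)$.
\end{proof}

\begin{theorem}\label{thm:length}
A request with span $[0,N]$ and tolerance $1/4$ can be answered in $O^*(n^2/s)$ time with $O^*(s)$ bits and sequential access.
In particular, the length of an LIS can be computed within these bounds.
\end{theorem}
\begin{proof}
At most $b+1$ calls of \textsc{Batch} are open at a time, and each uses $O^*(s)$ bits.

Let $A(J)$ be the number of calls of $\textsc{Batch}(J)$, and let $E(J)$ be the total size of the requests they execute.
Then $E=\sum_J|J|E(J)$ is the cost of the initial request.
Let $G(J)$ be the number of groups in Step~2 plus the number of rounds in Step~3, over all these calls.

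A request that reaches the limit $\lambda>1$ has more than $\lambda/2$ subrequests, and thus has size at least $\lambda/\polylog n$.
Likewise, a request that reaches Step~3 has size at least $s/\polylog n$.
With Lemma~\ref{lem:large}, we get
\[
G(J)\le O(\log n)\,A(J)+O^*(E(J)/s),\qquad
A(J')\le\polylog n\sum_{J\supsetneq J'}G(J).
\]
Multiply by the lengths of the windows and sum over each depth.
Only the polylogarithmic factors accumulate from one depth to the next, and $(\polylog n)^b=O^*(1)$.
Hence
\[
\sum_J|J|\,(A(J)+G(J))=O^*(n+E/s)=O^*(n^2/s)
\]
by Lemma~\ref{lem:cost}.

It remains to compare this sum with the running time.
Step~1 takes $|J|\polylog n$ time, and it is the only step that reads the input.
The computation in Step~2 takes $O^*(s)$ time per group and per round, and we charge a round to the call that answers it.
The computation in Step~3 takes $O^*(\sigma(r))$ time per request, which is $O^*(E/s)$ in total since $|J|\ge s$.

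Finally we count the movement of the input head, which each call returns to the left end of its window.
A group visits its windows in monotone sweeps, and these windows have total length at most $b|J|$.
So the group moves the head $|J|\polylog n$ steps outside its recursive calls.
A round in Step~3 moves it $O(|J|)$ steps.
All of this is covered by the sum above.

For the length of an LIS, use the query $(0,0)\to(N,U)$.
\end{proof}

\section{An algorithm for finding a longest increasing subsequence}

An answer for tolerance $1/4$ also gives a position of loss $0$ at the requested boundary.
This suffices to recover a subsequence.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We recursively output an LIS among the entries of a range of consecutive blocks that lie in $(x,z]$.
Initially the range is the whole input and $(x,z]=(0,U]$.
A single block is loaded into memory and solved by \textsc{Patience Sorting}.

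For a longer range, we apply Theorem~\ref{thm:length} to that range, with end positions $x,z$ and its middle boundary $t$.
We obtain a position $p$ such that an optimal path passes through $(t,p)$.
We then recurse on the first half with $(x,p]$ and on the second half with $(p,z]$.
The concatenation of the two outputs is an LIS, in input order.

We keep the parameters $K,B,\Gamma$ of the whole input, so a range of length $m\ge s$ takes $O^*(m^2/s)$ time.
The recursion has $O(\log n)$ levels, and the ranges of one level are disjoint.
The total time is therefore $O^*(n^2/s)$.
The recursion stack adds $O(\log^2n)$ bits.
\end{proof}

\section{Optimality for algorithms with sequential access}

We recall the known lower bound.

\begin{proposition}[{\cite[Theorem 6.2]{KOOST}}]\label{prop:lb}
A sequential access algorithm, even a randomized one, that computes the length of an LIS of a permutation of length $n$ with $S$ bits of working space takes $\Omega(n^2/S)$ time.
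\end{proposition}

Applying Theorem~\ref{thm:main} with the largest $s$ that fits into $S$ bits gives the matching upper bound.

\begin{corollary}\label{cor:tight}
There is a constant $C$ such that, for all $S$ with $2^{C\log^{7/8}n}\le S\le n$, the optimal running time of a sequential access algorithm for LIS with $S$ bits lies between $\Omega(n^2/S)$ and $(n^2/S)\cdot2^{O(\log^{7/8}n)}$.
\end{corollary}

\section{Concluding remarks}

The exponent of the time--space tradeoff for LIS with sequential access is now determined for all space bounds $n^\alpha$ with $0<\alpha\le1$.
Some questions remain.
Our overhead is subpolynomial rather than polylogarithmic, so for $s\ge\sqrt n$ the algorithms of~\cite{KOOST} are still preferable.
Our result also does not decide their question of whether LIS has a log-space algorithm.

The algorithm moves its input head in both directions.
We do not know whether $n^{1+o(1)}/S$ passes from left to right suffice when $S$ is far below $\sqrt n$.
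Finally, Theorem~\ref{thm:main} holds a fortiori with random access to the input, but Proposition~\ref{prop:lb} does not apply there.
It would be interesting to know whether random access allows a time--space product of $n^{2-\Omega(1)}$.

\end{document}
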